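\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=(\roman*)}

\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\ord}{\operatorname{ord}}

\title{\textbf{A polynomial height gap for orbits of rational self-maps}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the values of a rational function along an orbit of a rational self-map over $\Qb$ are eventually given by rational functions of the time on residue classes, unless their heights reach a fixed power of $N$ in every long interval of $N$ consecutive times.
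\end{abstract}

\textbf{MSC(2020)}: Primary: 37P55, 37P30; Secondary: 11G50, 11B37.

\section{Introduction}

Throughout, the base field is $\Qb$, and varieties are irreducible and quasi-projective. We write $\NN=\{0,1,2,\dots\}$, and $h$ is the absolute logarithmic Weil height. A \emph{progression} is a set $a+q\NN$ with $a\in\NN$ and $q\geq1$. Let $f$ be a rational self-map of a variety $X$. The orbit $x_0=x$, $x_{n+1}=f(x_n)$ of a point $x\in X(\Qb)$ is \emph{well defined} if $f$ is regular at every $x_n$. If a rational map $\varphi:X\dashrightarrow\PP^1$ is also regular at every $x_n$, we call $u_n=\varphi(x_n)$ a \emph{dynamical sequence} on $X$.

A basic problem in arithmetic dynamics is to decide how the heights $h(u_n)$ can grow. The slowest orders of growth seen in examples are $1$, $\log n$ and $n$. They come from periodic sequences, from $u_n=n$ and from $u_n=2^n$. Lower bounds of two kinds are known for rational maps.
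\begin{enumerate}
\item If $(u_n)$ takes infinitely many values, then $\limsup h(u_n)/\log n>0$. This is the height gap conjecture of Bell, Ghioca and Satriano, who proved it when $f$ is a morphism \cite{BGS21}. The general case is due to Bell, Hu and Satriano \cite{BHS20}, who also obtained versions along sets of positive density.
\item The Kawaguchi--Silverman conjecture \cite{KS16} predicts that the exponential growth rate of heights along a Zariski dense orbit is the first dynamical degree $\lambda_1(f)$. Exponential lower bounds are known in various cohomologically hyperbolic situations. See \cite{MW24,Xie24}.
\end{enumerate}

Further gap theorems are available for $D$-finite series \cite{BNZ20,BNZ23} and for sequences with values in a finitely generated group \cite{BCH21}. For upper bounds, see \cite{HS26} and its references.

As far as we know, the bounds in (i) are the best ones that hold for every rational map. They leave open which dynamical sequences have logarithmic height, and whether an order of growth such as $(\log n)^2$ can occur. They also leave open whether a Zariski dense orbit in dimension at least two can have height $O(\log n)$.

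We answer these questions here. Call a sequence $(u_n)$ in $\PP^1(\Qb)$ \emph{quasi-rational} if there are $q\geq1$ and $R_0,\dots,R_{q-1}\in\Qb(t)\cup\{\infty\}$ such that $u_n=R_i(n)$ for all sufficiently large $n\equiv i\pmod q$.

\begin{theorem}\label{main}
Let $(u_n)$ be a dynamical sequence on a variety $X$. Suppose that it is not quasi-rational. Then there is $N_0$ such that
\begin{equation}\label{window}
\max_{M\leq n\leq M+N}h(u_n)\geq N^{c}\qquad\text{for all }M\in\NN\text{ and all }N\geq N_0,
\end{equation}
where $c>0$ depends only on $\dim X$.
\end{theorem}

Since $h(R(n))=\deg R\cdot\log n+O(1)$, the number $\limsup h(u_n)/\log n$ always lies in $\NN\cup\{\infty\}$. It is finite exactly for the quasi-rational sequences.

Our exponent $c$ is small, and we expect that the true gap lies between $\log n$ and $n$. In Section 6 we prove this optimal gap when $f$ and $\varphi$ are morphisms; see Theorem \ref{linear}. We do not prove it for rational maps.

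Theorem \ref{main} has the following consequences.

\begin{corollary}\label{orbits}
Let $f$ be a rational self-map of a projective variety $X$, let $h_L$ be an ample height, and let $(x_n)$ be a well-defined orbit. Then one of the following holds.
\begin{enumerate}
\item The closure of the orbit is a finite union of points and rational curves. On each residue class modulo some $q$, we have $h_L(x_n)=\kappa\log n+O(1)$ for some $\kappa\in\NN$.
\item The sequence $h_L(x_n)$ satisfies the lower bound \eqref{window}, with an exponent depending only on $\dim X$.
\end{enumerate}
In particular, (ii) holds for every Zariski dense orbit when $\dim X\geq2$.
\end{corollary}

\begin{corollary}\label{recurrence}
Let $P,Q$ be polynomials in $k+1$ variables. Let $(u_n)$ be a sequence of integers with
\[
u_{n+k}=\frac{P(n,u_n,\dots,u_{n+k-1})}{Q(n,u_n,\dots,u_{n+k-1})}\qquad(n\in\NN),
\]
where no denominator vanishes. Suppose that $|u_n|$ is bounded by a polynomial in $n$, or just that $|u_n|\leq\exp(n^{o(1)})$. Then on each residue class modulo some $q$, the sequence is eventually a polynomial in $n$.
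\end{corollary}

\begin{corollary}\label{skew}
Let $k\geq1$ and let $F_t$ be an endomorphism of $\PP^k$ over $\Qb(t)$ of algebraic degree $\lambda\geq2$. Let $f$ be the rational self-map $(t,y)\mapsto(t+1,F_t(y))$ of $\PP^1\times\PP^k$. Then ample heights grow like $\lambda^n$ along every well-defined Zariski dense orbit. In particular, the Kawaguchi--Silverman conjecture holds for $f$.
\end{corollary}

To prove Theorem \ref{main}, we sort dynamical sequences by a transcendence degree. We say that $(X,f,x,\varphi)$ is \emph{normalized} if $u_n\neq\infty$ for all $n$, and $\{x_n\mid n\in P\}$ is Zariski dense in $X$ for every progression $P$. It is easy to reduce to this situation. The map $f$ is then dominant, and we define the \emph{order} of the sequence to be the transcendence degree of
\[
E=\Qb(\varphi,\ \varphi\circ f,\ \varphi\circ f^2,\ \dots)\subseteq\Qb(X).
\]
Sequences of order at most one come from curves and are easy to handle. Thus the content of Theorem \ref{main} is the next statement.

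\begin{theorem}\label{key}
A normalized dynamical sequence of order $d\geq2$ satisfies \eqref{window}, with an exponent depending only on $d$.
\end{theorem}

The proof compares the growth of degrees with the growth of heights. Suppose that $N$ consecutive points of an orbit have height at most $H$, and let $W$ be a subvariety containing many of them. If the degrees of the iterates restricted to $W$ exceed a certain power of $H$, the determinant method pushes these points into a smaller subvariety. If they do not, and $W$ is a proper subvariety, B\'ezout's inequality does the same for pairs of returns to $W$. This bounds the number of returns to any proper subvariety. It also shows that, when $H$ is a small power of $N$, the first $N$ iterates have small degree. With this information we find a prime at which part of the orbit can be interpolated $p$-adically. A second application of the determinant method then gives a contradiction.

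The determinant method is due to Bombieri--Pila \cite{BP89}, and we use Heath-Brown's $p$-adic form of it \cite{HB02}. Bounds that are polynomial in the degree were obtained in \cite{CCDN20,PS22}. Counting pairs of returns is a quantitative form of the argument for the weak dynamical Mordell--Lang theorem \cite{BGT15,BHS20}. The $p$-adic interpolation of iterates comes from \cite{BGT10,Poo14}. It was applied to slow degree growth in \cite{CX20}, and to height gaps for morphisms in \cite{BGS21}. For a given orbit of a rational map, no suitable prime is known to exist in general, because the orbit may meet the indeterminacy locus modulo every prime. Here the smallness of the heights provides one.

Section 2 collects facts on heights and degrees, proves the form of the determinant method that we need, and attaches a model to a normalized sequence. Section 3 treats sequences of order at most one. Section 4 contains the bound on returns to subvarieties. In Section 5 we give the $p$-adic argument and deduce the results above. Section 6 concerns the optimal gap for morphisms.

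\section{Preparations}

We fix notation for heights and degrees in subsection 2.1. Subsection 2.2 is about the determinant method and involves no dynamics. In subsection 2.3 we prepare the reduction to normalized sequences and construct their models.

\subsection{Heights and degrees}

Let $K$ be a number field. In this subsection and the next, constants implied by $\ll$ and $O(\cdot)$ depend only on $K$ and on the number of variables. For a finite prime $\fp$ of $K$, we write $O_\fp$ for the ring of integers of the completion $K_\fp$, and $\varpi$ for a uniformizer.

For $z\in\Qb^n$ we put $h(z)=h(1:z_1:\dots:z_n)$. The height $h(F)$ of a polynomial is the height of its vector of coefficients in this sense. We use the following standard facts. For the first two, see \cite[Chapter 1]{BG06}. The third is a weak form of the prime ideal theorem.
\begin{enumerate}[label=(H\arabic*)]
\item Let $F$ have degree at most $D$, where $D\geq1$. The values at $z$ of $F$ and of its first partial derivatives have height at most $h(F)+Dh(z)+O(\log 2D)$. The determinant of a $\nu\times\nu$ matrix has height at most $\log\nu!$ plus the sum of the heights of the rows. The same bound holds for the vector of maximal minors of a matrix with $\nu$ rows and at least $\nu$ columns.
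\item For $\alpha\in K^\times$ we have $\sum_\fp|\ord_\fp\alpha|\ll h(\alpha)$. A vector $z\in K^n$ is $\fp$-integral for all but $O(h(z))$ primes $\fp$.
\item For every $B\geq1$, there are at least $B$ primes of $K$ of norm $O(B^2)$.
\end{enumerate}

The \emph{degree} of a closed subset of $\Af^n$ is the sum of the degrees of its irreducible components. We use three facts from \cite{Hei83} without further comment. B\'ezout's inequality $\deg(Z\cap Z')\leq\deg Z\cdot\deg Z'$ holds. The closure of a linear projection of $Z$ has degree at most $\deg Z$. An irreducible closed subset $W$ is the common zero set of polynomials of degree at most $\deg W$.

\begin{lemma}\label{cramer}
Let $F\in\Qb[z_1,\dots,z_n]$ be irreducible of degree $\delta$, let $H\geq1$, and let $S\subseteq K^n$ be a set of zeros of $F$ of height at most $H$. Then one of the following holds.
\begin{enumerate}
\item Some polynomial of degree at most $\delta$ vanishes on $S$ and is not divisible by $F$.
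\item After multiplication by a nonzero scalar, $F$ has coefficients in $K$ and $h(F)\ll\delta^{n+1}H$.
\end{enumerate}
\end{lemma}

\begin{proof}
The polynomials of degree at most $\delta$ that vanish on $S$ are the solutions of a linear system over $K$. It has at most $(\delta+1)^n$ unknowns, and its rows have height at most $\delta H$. If (i) fails, then $F$ spans the space of solutions. Cramer's rule and (H1) give (ii).
\end{proof}

\subsection{The determinant method}

We state the basic estimate of \cite{HB02} in a form that applies both to Taylor series and to Mahler series.

\begin{lemma}\label{det}
Let $e\geq1$ and $H\geq1$, and let $S\subseteq K^{e+1}$ be a set of points of height at most $H$. Let $\fp$ be a prime of $K$. Suppose that for every monomial $P$ in $e+1$ variables and every $z\in S$ we have
\[
P(z)=\sum_{\alpha\in\NN^e}b_\alpha(P)\,c_\alpha(z),
\]
where $b_\alpha(P)\in\varpi^{|\alpha|}O_\fp$ does not depend on $z$, and $c_\alpha(z)\in O_\fp$ does not depend on $P$. Then $S$ lies in the zero set of a nonzero polynomial of degree $O(H^e)$.
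\end{lemma}

\begin{proof}
Let $P_1,\dots,P_\nu$ be the monomials of degree at most $D$, so that $\nu=\binom{D+e+1}{e+1}$. Take $z^{(1)},\dots,z^{(\nu)}\in S$ and put $\Delta=\det(P_i(z^{(j)}))$. By the Cauchy--Binet formula, $\ord_\fp\Delta$ is at least the minimum of $|\alpha_1|+\dots+|\alpha_\nu|$ over distinct $\alpha_1,\dots,\alpha_\nu\in\NN^e$. Put $\rho=\lfloor(\nu/2)^{1/e}\rfloor$. At most $\rho^e\leq\nu/2$ multi-indices have $|\alpha|<\rho$. Hence $\ord_\fp\Delta\geq\rho\nu/2$.

On the other hand, $h(\Delta)\ll\nu DH$ by (H1). If $\Delta\neq0$, then (H2) gives $D^{1+1/e}\ll\rho\ll DH$, that is, $D\ll H^e$. So for a suitable $D=O(H^e)$ all these determinants vanish. The monomials $P_i$ are then linearly dependent as functions on $S$.
\end{proof}

Much sharper versions of the next proposition can be found in \cite{CCDN20,PS22}. We include a proof of the crude form that we need.

\begin{proposition}\label{aux}
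There are constants $A=A(n)\geq1$ and $C=C(K,n)>1$ with the following property. Let $H\geq1$, and let $V\subseteq\Af^n$ be an irreducible closed subset of degree $\delta\geq CH^A$. Then there is a polynomial of degree at most $C\delta^A$ that vanishes at all points of $V\cap K^n$ of height at most $H$, and does not vanish identically on $V$.
\end{proposition}

\begin{proof}
Put $e=\dim V$. Since $\delta>1$, we have $1\leq e<n$. We may assume that $z_1,\dots,z_e$ are algebraically independent on $V$. For $i>e$, let $F_i(z_1,\dots,z_e,z_i)$ be the irreducible relation that holds on $V$. Then $\deg F_i\leq\delta$. Moreover, $V$ is an irreducible component of the common zero set of the $F_i$, so $\delta\leq\prod_i\deg F_i$. After renumbering, $F=F_{e+1}$ satisfies
\[
\delta^{1/n}\leq\deg F\leq\delta.
\]
Let $S\subseteq K^{e+1}$ be the projection of our set of points to the first $e+1$ coordinates. It suffices to find a polynomial of degree at most $C\delta^A$ that vanishes on $S$ and is not divisible by $F$.

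By Lemma \ref{cramer} and $H\leq\delta$, we may assume that $F$ is defined over $K$ and that $h(F)\ll\delta^{n+2}$. Put $F'=\partial F/\partial z_{e+1}$, which is not divisible by $F$. Let $z\in S$ satisfy $F'(z)\neq0$. By (H1)--(H3), there is a prime $\fp$ of norm $O(\delta^{2n+4})$ at which $z$ and $F$ are integral and $F'(z)$ is a unit. Choose such a prime for each $z$, and sort these points by the pair $(\fp,\ z\bmod\fp)$. There are $O(\delta^{(2n+4)(n+1)})$ classes.

Fix a class and a point $z^0$ in it. By Hensel's lemma, there is $\Phi\in O_\fp[[t_1,\dots,t_e]]$ such that every point of the class has the form
\[
(z_1^0+t_1,\ \dots,\ z_e^0+t_e,\ \Phi(t)),\qquad t=\varpi s,\quad s\in O_\fp^e.
\]
Expanding monomials in powers of $t$, we see that Lemma \ref{det} applies with $c_\alpha=s^\alpha$. So the class lies in the zero set of a nonzero polynomial of degree $O(H^e)$. If $A\geq n^2$ and $C$ is large, this degree is less than $\delta^{1/n}$, and the polynomial is not divisible by $F$. The product of $F'$ and these polynomials, one for each class, has the required properties when $A$ and $C$ are large enough.
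\end{proof}

\subsection{Models of dynamical sequences}

We begin with two standard consequences of Noetherianity.

\begin{lemma}\label{noether}
Let $(x_n)$ be a well-defined orbit of $f:X\dashrightarrow X$.
\begin{enumerate}
\item There are $n_0\in\NN$ and $q\geq1$ with the following property. For every $a\geq n_0$, the closure $X_a$ of $\{x_n\mid n\in a+q\NN\}$ is irreducible, and $\{x_n\mid n\in P\}$ is dense in $X_a$ for every progression $P\subseteq a+q\NN$.
\item Suppose that every tail of the orbit is dense in $X$, and let $U\subseteq X$ be a nonempty open set. Then there is $m\geq1$ such that any $m$ consecutive points of the orbit include a point of $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give $\Omega=\{x_n\mid n\in\NN\}$ the topology induced by the Zariski topology. It is a Noetherian space, and $f:\Omega\to\Omega$ is continuous.

(i) Choose a progression $P_0=n_0+q\NN$ for which the closure $Z$ of $\{x_n\mid n\in P_0\}$ in $\Omega$ is minimal. Every progression contained in $P_0$ then gives the same closure. The map $f^q$ sends each irreducible component of $Z$ into an irreducible component. So $f^{qj}(Z')\subseteq Z'$ for some component $Z'$ and some $j\geq1$. Now $Z'$ contains a point $x_n$ with $n\in P_0$, and hence all $x_{n+qji}$ with $i\in\NN$. Thus $Z'=Z$. This proves the assertion for $a=n_0$. For larger $a$, apply the continuous map $f^{a-n_0}$.

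(ii) The closed sets $\{y\in\Omega\mid f^i(y)\notin U\text{ for }0\leq i<m\}$ decrease with $m$ and have empty intersection. So one of them is empty.
\end{proof}

Now let $(X,f,x,\varphi)$ be normalized of order $d\geq1$. The points $x_n$ may have much larger heights than the $u_n$, so we replace $X$ by a model of the field $E$.

Put $\varphi_j=\varphi\circ f^j$, and let $\sigma:E\to E$ be the restriction of $f^*$. If $\varphi_j$ is algebraic over the field generated by its predecessors, then applying $\sigma$ shows that all later $\varphi_i$ are algebraic over that field. Hence $\varphi_0,\dots,\varphi_{d-1}$ is a transcendence basis of $E$. As a subfield of $\Qb(X)$, the field $E$ is finitely generated. So $E=\Qb(\varphi_0,\dots,\varphi_{d-1},\omega)$ for some $\ZZ$-linear combination $\omega$ of finitely many $\varphi_j$. Let $Y$ be the closure of the image of
\[
\pi=(\varphi_0,\dots,\varphi_{d-1},\omega):X\dashrightarrow\Af^{d+1}.
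\]
It is an irreducible hypersurface $\{F_Y=0\}$ with function field $E$, and $\sigma$ defines a dominant rational self-map $g$ of $Y$. We write $z=(z_1,\dots,z_{d+1})$ for the coordinates, and we put $w=(z_1,\dots,z_d)$ and $y_n=\pi(x_n)$. Thus $z_1(y_n)=u_n$, and there are constants $C$ and $k_0$ such that
\begin{equation}\label{hy}
h(y_n)\leq C\Big(1+\max_{n\leq i\leq n+k_0}h(u_i)\Big)\qquad\text{for all }n.
\end{equation}
We fix a number field $K$ over which all these data, including $F_Y$ and $g$, are defined. Then $y_n\in K^{d+1}$ for all $n$.

Let $Y^\circ\subseteq Y$ be the nonempty open set where $\partial F_Y/\partial z_{d+1}\neq0$. The map $w:Y^\circ\to\Af^d$ is \'etale. By generic flatness, there is a nonempty open set $U\subseteq X$ on which $\pi$ is a flat morphism to $Y^\circ$. We call $a\in\NN$ \emph{good} if $x_a\in U$. By Lemma \ref{noether}(ii), we can fix $m$ such that any $m$ consecutive elements of $\NN$ include a good one.

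The sequence $(y_n)$ may pass through the indeterminacy locus of $g$. Seen from a good time, however, it behaves like an orbit.

\begin{lemma}\label{good}
\begin{enumerate}
\item If $a$ is good and $j\in\NN$, then the rational map $g^j$ is regular at $y_a$, and $g^j(y_a)=y_{a+j}$.
\item For every progression $P$, the set $\{y_n\mid n\in P\}$ is dense in $Y$.
\item If $a<b$ are good, then $y_a\neq y_b$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\mathcal O_{Y,y_a}\to\mathcal O_{X,x_a}$ is faithfully flat, so $\mathcal O_{X,x_a}\cap E=\mathcal O_{Y,y_a}$. The functions $\sigma^j(z_k)$ are linear combinations of the $\varphi_i$. Hence they lie in this intersection, and their values are the coordinates of $y_{a+j}$. This proves (i). Part (ii) holds because $\pi$ is dominant. If $y_a=y_b$ in (iii), then (i) gives $y_{a+j}=y_{b+j}$ for all $j$. So $y_n$ is constant on $a+(b-a)\NN$, contrary to (ii).
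\end{proof}

\section{The case of order at most one}

In this case the dynamics takes place on a curve, and the dichotomy can be read off directly. This is the only place where rational functions of $n$ arise.

\begin{proposition}\label{curves}
Let $(u_n)$ be a normalized dynamical sequence of order at most one. Then either there is $R\in\Qb(t)$ with $u_n=R(n)$ for all large $n$, or there is $\varepsilon>0$ with $h(u_n)\geq\varepsilon n$ for all large $n$.
\end{proposition}

\begin{proof}
If the order is zero, then $\varphi$ is constant. Suppose that it is one, and let $\overline Y\supseteq Y^\circ$ be the smooth projective model of $Y$. Then $g$ and $z_1$ extend to nonconstant morphisms $g:\overline Y\to\overline Y$ and $\psi:\overline Y\to\PP^1$. Fix a good $a$ and put $P_n=g^n(y_a)\in\overline Y$. By Lemma \ref{good}(i), we have $u_{a+n}=\psi(P_n)$. By Lemma \ref{good}(ii), the $P_n$ are distinct. So $g$ has infinite order, and $\overline Y$ has genus at most one. Put $L=\psi^*\mathcal O(1)$ and $h_L=h\circ\psi$. Then $h_L(P_n)=h(u_{a+n})$ tends to infinity, by Northcott's theorem.

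If $\deg g\geq2$, then $2g^*L-3L$ is ample. Hence $h_L(P_{n+1})\geq\frac32h_L(P_n)-O(1)$, and the heights grow exponentially.

If $\deg g=1$ and the genus is one, then an iterate of $g$ is the translation by a non-torsion point. The N\'eron--Tate height shows that $h_L(P_n)$ grows quadratically.

It remains to consider an automorphism $g$ of $\PP^1$. In a suitable coordinate $t$, it is $t\mapsto\mu t$ or $t\mapsto t+1$. In the first case, $\mu$ is not a root of unity and $t(P_0)\neq0,\infty$. So $h_L(P_n)=n\,h(\mu)\deg\psi+O(1)$ with $h(\mu)>0$. In the second case, $t(P_0)\neq\infty$, and $u_{a+n}=\psi(t(P_0)+n)$ is a rational function of $n$.
\end{proof}

\section{A counting argument}

In this section we bound the number of good times at which $y_n$ lies on a given proper subvariety. We fix a normalized sequence of order $d\geq2$ and keep the notation of subsection 2.3. For integers $M\geq0$ and $N\geq1$, we put
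\[
H=2+\max_{M\leq n\leq M+2N}h(y_n),\qquad T=\{a\text{ good}\mid M\leq a<M+N\}.
\]
For a closed set $Z\subseteq Y$, we put $T_Z=\{a\in T\mid y_a\in Z\}$.

The symbol $\poly(B)$ stands for a quantity $CB^A$. Here $A$ depends only on $d$, while $C$ may depend on the data fixed in subsection 2.3. Neither of them depends on $M$, on $N$, or on the subvarieties under consideration.

Let $W\subseteq Y$ be an irreducible closed subset that contains $y_a$ for some good $a$. By Lemma \ref{good}(i), every $g^j$ restricts to a rational map on $W$. Let $\Gamma_j(W)\subseteq\Af^{d+1}\times\Af^{d+1}$ be the closure of its graph, with coordinates $(z,z')$. Put
\[
\delta_j(W)=\deg\Gamma_j(W).
\]
Then $\delta_0(W)=\deg W$. The set $\Gamma_j(W)$ is irreducible of dimension $\dim W$, and it contains $(y_b,y_{b+j})$ for every good $b$ with $y_b\in W$.

We first show that these degrees cannot jump.

\begin{lemma}\label{jump}
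There is a constant $C_0$, independent of $W$, such that $\delta_j(W)\leq C_0\max_{0\leq i<j}\delta_i(W)$ for all $j\geq1$.
\end{lemma}

\begin{proof}
For each $1\leq l\leq m$, cover the domain of definition of $g^l$ by finitely many open sets, on each of which $g^l=(P_1/Q,\dots,P_{d+1}/Q)$ for polynomials $P_k$ and $Q$ with $Q$ nowhere zero. Let $D_0$ bound the degrees of all these polynomials.

Fix a good $a$ with $y_a\in W$. Let $i$ be the largest integer such that $0\leq i<j$ and $a+i$ is good. Then $l=j-i\leq m$, and $g^l$ is regular at $y_{a+i}$. Choose one of the formulas above with $Q(y_{a+i})\neq0$. Then $Q(z')$ does not vanish identically on $\Gamma_i(W)$. The equations
\[
Q(z')z_k''=P_k(z')\qquad(1\leq k\leq d+1)
\]
cut out a closed subset of $\Gamma_i(W)\times\Af^{d+1}$ of degree at most $(D_0+1)^{d+1}\delta_i(W)$. It has exactly one irreducible component on which $Q(z')$ is not identically zero. Since $g^j=g^l\circ g^i$ near $y_a$, the projection of this component to the coordinates $(z,z'')$ is dense in $\Gamma_j(W)$. So we can take $C_0=(D_0+1)^{d+1}$.
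\end{proof}

The next lemma compares the degrees with the heights.

\begin{lemma}\label{dichotomy}
Let $W\subseteq Y$ be irreducible of dimension $e\geq1$ and degree at most $D$, with $T_W\neq\varnothing$. We allow $W=Y$. Then one of the following holds.
\begin{enumerate}
\item $\delta_j(W)\leq\poly(DH)$ for all $0\leq j\leq N$.
\item $T_W=T_Z$ for a closed set $Z\subseteq W$ with $\dim Z<e$ and $\deg Z\leq\poly(DH)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ and $C$ be the constants of Proposition \ref{aux} for $n=2d+2$, and put $\Theta=\max\{D,C(2H)^A\}$. If $\delta_j(W)\leq\Theta$ for all $j\leq N$, then (i) holds. Otherwise, let $j\leq N$ be the first index with $\delta_j(W)>\Theta$. Then $j\geq1$, and $\delta_j(W)\leq C_0\Theta$ by Lemma \ref{jump}.

The points $(y_a,y_{a+j})$ with $a\in T_W$ are $K$-points of $\Gamma_j(W)$ of height at most $2H$. Proposition \ref{aux} gives a polynomial $G$ of degree at most $\poly(DH)$ that vanishes at these points but not on all of $\Gamma_j(W)$. Let $Z$ be the closure of the first projection of $\Gamma_j(W)\cap\{G=0\}$. Then (ii) holds.
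\end{proof}

\begin{proposition}\label{count}
Let $0\leq e\leq d-1$, and let $Z\subseteq Y$ be a closed set of dimension at most $e$ and degree at most $D$. Then
\[
\#T_Z\leq\poly(DH)\,N^{1-2^{-e}}.
\]
\end{proposition}

\begin{proof}
We use induction on $e$. For $e=0$, Lemma \ref{good}(iii) gives $\#T_Z\leq D$. Let $e\geq1$. Since $Z$ has at most $D$ components, we may assume that $Z=W$ is irreducible of dimension $e$ and that $T_W\neq\varnothing$. In case (ii) of Lemma \ref{dichotomy}, the induction hypothesis applies. So we assume that $\delta_j(W)\leq\poly(DH)$ for all $j\leq N$.

Fix $1\leq j\leq N$, and put $S_j=\{a\in T_W\mid a+j\in T_W\}$. Let $W_j$ be the closure of the second projection of $\Gamma_j(W)$. Its degree is at most $\delta_j(W)$.

We have $W_j\neq W$. Indeed, otherwise $g^j$ would fix the generic point of $W$, and so would every $g^{ij}$. For $a\in T_W$, we would get $y_{a+ij}=g^{ij}(y_a)\in W$ for all $i\in\NN$. This contradicts Lemma \ref{good}(ii). Two possibilities remain.
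\begin{enumerate}
\item Suppose that $W_j\subsetneq W$. Then $\dim W_j<e$, and $a+j\in T_{W_j}$ for every $a\in S_j$.
\item Suppose that $W_j\not\subseteq W$. Choose a polynomial $P$ of degree at most $D$ that vanishes on $W$ but not on $W_j$. Let $Z_j$ be the closure of the first projection of $\Gamma_j(W)\cap\{P(z')=0\}$. Then $\dim Z_j<e$, $\deg Z_j\leq D\delta_j(W)$, and $S_j\subseteq T_{Z_j}$.
\end{enumerate}
In both cases, the induction hypothesis gives $\#S_j\leq\poly(DH)N^{1-2^{1-e}}$. Therefore
\[
\binom{\#T_W}{2}=\sum_{j=1}^{N}\#S_j\leq\poly(DH)\,N^{2-2^{1-e}}.
\]
Taking square roots completes the induction.
\end{proof}

\section{End of the proof}

We now add a $p$-adic argument to Proposition \ref{count}. The notation is that of Section 4, so that $d\geq2$.

\begin{proposition}\label{NH}
For all $M\geq0$ and $N\geq1$, we have $N\leq\poly(H)$.
\end{proposition}

\begin{proof}
Throughout the proof we may assume that $N$ exceeds any given quantity of the form $\poly(H)$. In particular, $N\geq8m$. Then the set $T'=\{a\in T\mid a<M+N/4\}$ has at least $N/(8m)$ elements.

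Put $\varepsilon=1/(128m^2)$. The proper closed subsets $Z\subsetneq Y$ that occur in Steps 1 and 2 have degree at most $\poly(H)$. By Proposition \ref{count}, we may assume that all of them satisfy
\begin{equation}\label{sparse}
\#T_Z\leq\varepsilon N<\#T.
\end{equation}

\textbf{Step 1:} \emph{The first $N$ iterates have small equations.}

By \eqref{sparse}, case (ii) of Lemma \ref{dichotomy} does not occur for $W=Y$. So $\delta_j(Y)\leq\poly(H)$ for $0\leq j\leq N$. Let $G(z,z')$ be a polynomial of degree at most $\poly(H)$ that does not vanish identically on $\Gamma_j(Y)$. Applying \eqref{sparse} to the closure of the first projection of $\Gamma_j(Y)\cap\{G=0\}$, we get
\begin{equation}\label{sparse2}
\#\{a\in T\mid G(y_a,y_{a+j})=0\}\leq\varepsilon N.
\end{equation}

For $0\leq j<N$ and $1\leq k\leq d+1$, let $F_{j,k}(w,s)$ be the irreducible polynomial with $F_{j,k}(w,\sigma^j(z_k))=0$ in $E$. Its degree is at most $\delta_j(Y)$. We apply Lemma \ref{cramer} to its zeros $(w(y_a),z_k(y_{a+j}))$ with $a\in T$. The first alternative of that lemma is ruled out by \eqref{sparse2}. So we can normalize $F_{j,k}$ to have coefficients in $K$ and height at most $\poly(H)$. Put
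\[
Q_j(z,z')=\frac{\partial F_Y}{\partial z_{d+1}}(z')\cdot\prod_{k=1}^{d+1}\frac{\partial F_{j,k}}{\partial s}(w,z_k')\cdot\det\Big(\frac{\partial F_{j,k}}{\partial z_l}(w,z_k')\Big)_{1\leq k,l\leq d}.
\]
None of these factors vanishes identically on $\Gamma_j(Y)$. For the first, this holds because $g^j$ is dominant. For the middle ones, it holds because $F_{j,k}$ is irreducible and involves $s$. By implicit differentiation, the last factor is a nonzero multiple of the Jacobian of $\sigma^j(z_1),\dots,\sigma^j(z_d)$ with respect to $w$. This Jacobian is nonzero, because these functions are algebraically independent.

\textbf{Step 2:} \emph{The choice of a base point and a prime.}

Apply \eqref{sparse2} to each $Q_j$ and average over $T'$. We find $a\in T'$ such that $Q_j(y_a,y_{a+j})=0$ for at most $8m\varepsilon N=N/(16m)$ of the indices $0\leq j<N$. We fix this $a$.

Say that $j$ is \emph{regular at $\fp$} if $y_a$, $y_{a+j}$, $F_Y$ and $F_{j,1},\dots,F_{j,d+1}$ are $\fp$-integral, and $Q_j(y_a,y_{a+j})$ is a $\fp$-unit. In that case every factor of $Q_j(y_a,y_{a+j})$ is a $\fp$-unit. By (H1) and (H2), there is a positive integer $B\leq\poly(H)$ such that each $j$ with $Q_j(y_a,y_{a+j})\neq0$ is regular at all but at most $B$ primes. By (H3), there are $16mB$ primes of norm at most $\poly(H)$. Averaging over them, we find one prime $\fp$ at which at most $N/(8m)$ of the indices $0\leq j<N$ fail to be regular. We fix this $\fp$. The set
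\[
I=\{0\leq i<N/2\mid i,\ i+1,\ \dots,\ i+m-1\text{ are regular at }\fp\}
\]
has at least $N/4$ elements.

\textbf{Step 3:} \emph{An iterate that is $\fp$-adically close to the identity.}

Since $y_a\in Y^\circ$, the functions $t=w-w(y_a)$ are local coordinates on $Y$ at $y_a$. Let $E_K=K(z_1,\dots,z_{d+1})\subseteq E$ be the function field of $Y$ over $K$. It is stable under $\sigma$. Taylor expansion at $y_a$ gives an embedding $\tau$ of $E_K$ into the fraction field of $K_\fp[[t]]$. Put $\tau_j=\tau\circ\sigma^j$. By Lemma \ref{good}(i), for every $j\in\NN$ the vector $\tau_j(z)$ consists of power series, and its constant term is $y_{a+j}$.

Let $\Lambda=O_\fp[[t]]$, with maximal ideal $\fm=(\varpi,t_1,\dots,t_d)$. Suppose that $j$ is regular at $\fp$. The formal implicit function theorem over $O_\fp$, applied to $F_{j,k}$, shows that $\tau_j(z_k)\in\Lambda$ for all $k$. In particular, $\tau_j$ maps $E_K$ into the fraction field of $\Lambda$. Since the determinant in $Q_j$ is a unit, the linear part of $\tau_j(w)$ lies in $\mathrm{GL}_d(O_\fp)$.

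The set $(\Lambda/\fm^2)^{d+1}$ has at most $\poly(H)$ elements, and $\#I\geq N/4$. By the pigeonhole principle, there are $i$ and $i+r$ in $I$ such that
\[
1\leq r\leq\poly(H),\qquad\tau_{i+r}(z)\equiv\tau_i(z)\pmod{\fm^2}.
\]
Put $\xi=\tau_i(w)-w(y_{a+i})$ and $\xi'=\tau_{i+r}(w)-w(y_{a+i})$. Then $\Lambda=O_\fp[[\xi]]$ and $\xi'\equiv\xi\pmod{\fm^2}$. Let $\theta$ be the continuous $O_\fp$-algebra endomorphism of $\Lambda$ with $\theta(\xi)=\xi'$. It induces the identity on the graded ring $\bigoplus_k\fm^k/\fm^{k+1}$. So it is an automorphism, and
\begin{equation}\label{theta}
(\theta-1)^k\Lambda\subseteq\fm^k\qquad\text{for all }k\in\NN.
\end{equation}

By construction, $\theta\tau_i(w)=\tau_{i+r}(w)$. The elements $\theta\tau_i(z_{d+1})$ and $\tau_{i+r}(z_{d+1})$ of $\Lambda$ are both roots of $F_Y(\tau_{i+r}(w),\,\cdot\,)$. They have the same reduction modulo $\fm$. This reduction is a simple root, because the first factor of $Q_{i+r}(y_a,y_{a+i+r})$ is a unit. So the two roots are equal.

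Extending $\theta$ to the fraction field of $\Lambda$, we get $\theta\circ\tau_i=\tau_{i+r}$ on $E_K$. We compose with powers of $\sigma$ and iterate, and obtain
\begin{equation}\label{iterate}
\theta^n\circ\tau_{i+l}=\tau_{i+l+nr}\qquad\text{for all }l,n\in\NN.
\end{equation}

\textbf{Step 4:} \emph{A hypersurface with too many returns.}

Fix $0\leq l<m$, and let $P$ be a monomial in $z_1$ and $z_2$. Since $i+l$ is regular at $\fp$, the series $\phi=\tau_{i+l}(P)$ lies in $\Lambda$. By \eqref{iterate},
\[
P(y_{a+i+l+nr})=(\theta^n\phi)(0)=\sum_{k\geq0}\big((\theta-1)^k\phi\big)(0)\binom nk.
\]
By \eqref{theta}, the coefficient of $\binom nk$ lies in $\varpi^kO_\fp$. So Lemma \ref{det} applies with $e=1$. It gives a nonzero polynomial $G_l(z_1,z_2)$ of degree $O(H)$ that vanishes at $y_{a+i+l+nr}$ for all $n\in\NN$ with $a+i+l+nr<M+N$.

Since $d\geq2$, the functions $z_1$ and $z_2$ are algebraically independent on $Y$. Hence $Z=Y\cap\{G_0\cdots G_{m-1}=0\}$ is a proper closed subset of $Y$, of degree at most $\poly(H)$.

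We have $a+i<M+3N/4$. So for $0\leq n\leq N/(8r)$, the block of $m$ consecutive integers that starts at $a+i+nr$ lies in $[M,M+N)$. Each such block contains a good integer, which then belongs to $T_Z$. An integer lies in at most $m$ blocks. Together with Proposition \ref{count}, this gives
\[
\frac{N}{8mr}\leq\#T_Z\leq\poly(H)\,N^{1-2^{1-d}}.
\]
Since $r\leq\poly(H)$, we conclude that $N\leq\poly(H)$.
\end{proof}

The statements of the introduction now follow.

\begin{proof}[Proof of Theorem \ref{key}]
By Proposition \ref{NH} and \eqref{hy}, there are constants $A=A(d)\geq1$ and $C$ such that
\[
N\leq C\Big(1+\max_{M\leq n\leq M+2N+k_0}h(u_n)\Big)^A
\]
for all $M\geq0$ and $N\geq1$. This gives \eqref{window} with $c=1/(2A)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
All $u_n$ lie in $\PP^1(K)$ for some number field $K$. Choose $\alpha\in\Qb\setminus K$ and compose $\varphi$ with $u\mapsto1/(u-\alpha)$. This changes heights by a bounded amount and does not affect quasi-rationality. So we may assume that $u_n\neq\infty$ for all $n$.

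Take $n_0$, $q$ and $X_a$ as in Lemma \ref{noether}(i). For $n_0\leq a<n_0+q$, the maps $f^q$ and $\varphi$ restrict to $X_a$. The system $(X_a,f^q,x_a,\varphi)$ is normalized, of order at most $\dim X$. Since $(u_n)$ is not quasi-rational, one of the sequences $(u_{a+qn})_n$ is not eventually given by a rational function. By Proposition \ref{curves} or Theorem \ref{key}, it satisfies \eqref{window} with an exponent $c'>0$ that depends only on $\dim X$. For large $N$, every interval $[M,M+N]$ contains at least $N/(2q)$ consecutive elements of $a+q\NN$. So \eqref{window} holds for the original sequence with $c=c'/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{orbits}]
Embed $X$ in $\PP^k$ by a multiple of $L$. The orbit lies in $\PP^k(K)$ for some number field $K$. Choose a hyperplane whose coefficients are linearly independent over $K$. It contains no $K$-point, so the affine coordinates on its complement give $k$ dynamical sequences. Their heights are at most $Ch_L(x_n)+C'$ for suitable positive constants $C$ and $C'$. If one of them is not quasi-rational, then Theorem \ref{main} gives (ii), after halving the exponent.

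Otherwise, there are $q\geq1$ and morphisms $\rho_i:\PP^1\to X$ such that $x_n=\rho_i(n)$ for all large $n\equiv i\pmod q$. On this residue class, $h_L(x_n)=\deg(\rho_i^*L)\log n+O(1)$. So (i) holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{recurrence}]
The points $(n,u_n,\dots,u_{n+k-1})$ form a well-defined orbit of a rational self-map of $\Af^{k+1}$. By Theorem \ref{main}, the sequence $(u_n)$ is quasi-rational. A rational function that takes integer values on a progression is a polynomial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{skew}]
Write the orbit as $(t_n,y_n)$. Since it is dense, we have $t_0\neq\infty$ and $t_n=t_0+n$. By the Nullstellensatz over $\Qb(t)$, there is a constant $C$ such that
\[
|h(F_t(y))-\lambda h(y)|\leq C(1+h(t))
\]
for all $y\in\PP^k(\Qb)$ and all but finitely many $t\in\Qb$; see \cite{CS93}. So $h(y_{n+1})=\lambda h(y_n)+O(\log n)$. By telescoping, the limit $\widehat h=\lim\lambda^{-n}h(y_n)$ exists, and
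\[
h(y_n)=\widehat h\,\lambda^n+O(\log n).
\]
If $\widehat h=0$, then the orbit has height $O(\log n)$, which contradicts Corollary \ref{orbits}. So $\widehat h>0$. Finally, the second component of $f^n$ has degree $\lambda^n$ in $y$ and degree $O(\lambda^n)$ in $t$. Hence $\lambda_1(f)=\lambda$.
\end{proof}

\section{The optimal gap}

The sequence $u_n=2^n$ shows that the gap above $\log n$ cannot extend beyond linear growth. We now prove that for morphisms it extends exactly that far.

\begin{theorem}\label{linear}
Let $f:X\to X$ and $\varphi:X\to\PP^1$ be morphisms, let $x\in X(\Qb)$, and put $u_n=\varphi(f^n(x))$. If $h(u_n)=o(n)$, then $(u_n)$ is quasi-rational.
\end{theorem}

For a morphism, every prime of good reduction gives $p$-adic information on the orbit, as in \cite{BGS21}. We combine this with an auxiliary polynomial in the style of Perelli--Zannier \cite{PZ84}. This lowers the height to $O(\log n)$, and then Theorem \ref{main} applies.

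We use Siegel's lemma in the following form \cite[Section 2.9]{BG06}. Let $\kappa=[K:\mathbb Q]$. Consider $\mu$ homogeneous linear equations over $K$ in $\nu\geq2\kappa\mu$ unknowns, each with a coefficient vector of height at most $h_0$. Then there is a nonzero solution in $\ZZ^\nu$ whose entries have absolute value at most $\nu e^{h_0}$.

\begin{proof}[Proof of Theorem \ref{linear}]
By Theorem \ref{main}, it suffices to show that $h(u_n)=O(\log n)$. For this purpose we may discard finitely many terms, and we may treat the residue classes modulo any integer separately.

Choose a number field $K$ of degree $\kappa$ and a prime $\fp$ such that $X$, $f$, $\varphi$ and $x$ extend to a model $\mathcal X$ of finite type over the local ring of $K$ at $\fp$. Fix a positive integer $s$ that is large in terms of $K$ alone. The reduction of the orbit is eventually periodic, so we may assume that the reduction $\bar x$ of $x$ is fixed. Let $(\mathcal B,\fn)$ be the local ring of $\mathcal X$ at $\bar x$, and let $\theta=f^*$ be the induced local endomorphism. Replacing $\varphi$ by $1/\varphi$ if necessary, we have $\varphi\in\mathcal B$.

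The ring $\mathcal B/\fn^{s+1}$ is finite, so some power of $\theta$ is idempotent on it. Passing to residue classes once more, we may assume that $(\theta^2-\theta)\mathcal B\subseteq\fn^{s+1}$. Since $\theta$ and $\theta^2$ are local ring homomorphisms, it follows that $(\theta^2-\theta)\fn^k\subseteq\fn^{k+s}$ for all $k\in\NN$. Hence $\theta^l(\theta-1)^l\mathcal B\subseteq\fn^{sl}$ for all $l$. We apply this to the powers of $\varphi$ and evaluate at $x$. Writing $\Delta$ for the forward difference operator, we find that each sequence $b_n=u_n^i$ with $i\in\NN$ satisfies
\begin{equation}\label{differences}
\ord_\fp(\Delta^kb)_n\geq sl\qquad\text{whenever }k\geq l\text{ and }n\geq l.
\end{equation}

Our subsequence still has height $o(n)$. So we can choose an integer $D\geq2$ with $h(u_n)\leq\max\{n,D\}$ for all $n$. Consider
\[
v_n=\sum_{0\leq i<8\kappa}\ \sum_{0\leq j<D}a_{ij}\binom nj u_n^i.
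\]
From now on, the constants implied by $\ll$ depend only on $K$. The $4D$ equations $v_0=\dots=v_{4D-1}=0$ in the $8\kappa D$ unknowns $a_{ij}$ have height $\ll D$. By Siegel's lemma, they have a nonzero integer solution with $\log\max|a_{ij}|\ll D$.

We claim that $v_n=0$ for all $n$. Otherwise, let $N\geq4D$ be the first index with $v_N\neq0$. Since $\binom Nj\leq2^N$ and $h(u_N)\leq N$, we have $h(v_N)\ll N$. Put $l=\lceil N/4\rceil$ and $k=N-l$, so that $k\geq l+D$. All earlier terms vanish, so $v_N=(\Delta^kv)_l$. For $c_n=\binom nj$ and $b_n=u_n^i$, the Leibniz rule reads
\[
(\Delta^k(cb))_l=\sum_{\iota=0}^{j}\binom k\iota(\Delta^\iota c)_l\,(\Delta^{k-\iota}b)_{l+\iota}.
\]
Here $k-\iota\geq l$, because $j<D$. So \eqref{differences} gives $\ord_\fp v_N\geq sl\geq sN/4$. By (H2), we get $sN\ll h(v_N)\ll N$. This is impossible when $s$ is large in terms of $K$, and the claim follows.

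Thus $P(n,u_n)=0$ for all $n$, where $P$ is a fixed nonzero polynomial with rational coefficients. For all but finitely many $n$, the polynomial $P(n,\,\cdot\,)$ is nonzero, and it has bounded degree and height $O(\log n)$. Hence its root $u_n$ has height $O(\log n)$, as required.
\end{proof}

\end{document}
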